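\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\begin{document}

\title{Global minimizers of a free boundary problem and area minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a strictly area minimizing hypercone with an isolated singularity. We prove that every area minimizing hypersurface asymptotic to $C$ is approached at infinity by the zero set of a global minimizer of $\int|\nabla u|^2+\chi_{(-1,1)}(u)$, and conversely. We also show that the solutions which Liu, Wang and Wei built from the Simons cone in $\R^8$ are global minimizers, as they conjectured. For Simons cones of large dimension we classify the minimizers completely. Modulo translations they form a foliation, and exactly two of its leaves have a singular free boundary.
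\end{abstract}

\section{Introduction}

We consider functions $u:\R^n\to[-1,1]$ which solve
\begin{equation}\label{FB}
\Delta u=0\ \text{ in }\Omega_u:=\{|u|<1\},\qquad |\nabla u|=1\ \text{ on }\partial\Omega_u .
\end{equation}
This is the Euler--Lagrange equation of the phase transition energy
\[
J(u)=\int\big[\,|\nabla u|^2+\chi_{(-1,1)}(u)\big].
\]
We call $u$ a \emph{global minimizer} if it minimizes $J$ in every ball for its own boundary values. We call it \emph{classical} if $\partial\Omega_u$ is smooth and $u$ is smooth up to it. Its level sets are $\Gamma_t(u):=\overline{\Omega_u}\cap\{u=t\}$, $|t|\le1$.

At large scales $J$ behaves like area. By the work of Savin and Valdinoci \cite{Sa,Va}, global minimizers are one dimensional for $n\le7$. Kamburov \cite{Kam} found a nontrivial monotone solution in $\R^9$. Liu, Wang and Wei \cite{LWW} took a Hardt--Simon leaf $S$ of the Simons cone in $\R^8$ and constructed, for small $\varepsilon$, a stable solution $u_\varepsilon$ near $\varepsilon^{-1}S$. With these solutions as barriers they obtained one nontrivial global minimizer. They conjectured that the $u_\varepsilon$ are themselves minimizers, and stated without proof that every leaf is asymptotic to a minimizer. For later work on stable solutions and on regularity, see \cite{CFFS,An}.

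More is known for the Allen--Cahn equation. Pacard and Wei \cite{PW} constructed stable solutions from strictly stable, strictly minimizing cones, and minimizers asymptotic to Lawson cones were obtained in \cite{LWW2}. Lee and Sarnataro \cite{LS} recently studied the minimizers which approach a Simons cone at the rate of the leaves. They proved symmetry, ordering, and uniqueness for the central value of the parameter. They left open the existence of a foliation.

\medskip

Our aim is to describe all the minimizers of $J$ asymptotic to a given cone. Throughout, $C\subset\R^n$ is a non-flat, strictly area minimizing hypercone, smooth outside the origin. Its sides are $E^\pm$, its normal $\nu$ points into $E^+$, and its link is $\Sigma$. Let $\lambda_1<\lambda_2\le\dots$ be the eigenvalues of $-\Delta_\Sigma-|A_\Sigma|^2$, with eigenfunctions $\psi_j$ and $\psi_1>0$. Put
\[
\mu=\tfrac{n-3}2,\qquad \beta_j=-\mu+\sqrt{\mu^2+\lambda_j},\qquad \zeta_j=r^{\beta_j}\psi_j .
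\]
The cone is strictly stable if $\beta_1>-\mu$. If $\beta_1=-\mu$, we set instead $\zeta_1=r^{-\mu}\psi_1\log r$. The number $I$ of indices with $\beta_j<1$ is the Morse index of $\Sigma$ in the sphere.

We say that $u$ is \emph{asymptotic to $C$} if $u(R\,\cdot)\to\chi_{E^+}-\chi_{E^-}$ in $L^1_{loc}$ as $R\to\infty$. A boundary $\partial E$ is asymptotic to $C$ if $E/R\to E^+$. Fix any $\sigma\in(0,1/4)$.

\begin{theorem}\label{T1}
For every area minimizing boundary $M$ asymptotic to $C$ there is a global minimizer $u$ with the following property: outside a compact set, $u$ is classical and $\Gamma_t(u)$ is the normal graph over $M$ of a function $t+O(|x|^{\sigma-1})$. Conversely, every global minimizer asymptotic to $C$ is related in this way to an area minimizing boundary asymptotic to $C$.
\end{theorem}

Neither symmetry nor strict stability is assumed. The hypersurface $M$ may be singular and may cross $C$, and there is no small parameter.

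Far out, $\Gamma_0(u)$ is the normal graph over $C$ of a function $f_u$. We call $u$ \emph{tame} if $f_u=O(r^\beta)$ for some $\beta<1$. Let $\cM$ be the set of tame global minimizers asymptotic to $C$.

\begin{theorem}\label{T2}
There is a surjective map $a=(a_1,\dots,a_I):\cM\to\R^I$ with the following properties.

(i) If $a(u)=a(v)$, then $f_u-f_v=O(r^{-\mu})$. Otherwise the leading term of $f_u-f_v$ is $\sum_{\beta_j=\beta}(a_j(u)-a_j(v))\zeta_j$, where $\beta$ is the largest $\beta_j$ with $a_j(u)\ne a_j(v)$.

(ii) The minimizers with given $a_2,\dots,a_I$ are totally ordered. Among them, $a_1$ determines the minimizer, except for at most countably many values.
\end{theorem}

Let $S^\pm\subset E^\pm$ be the Hardt--Simon leaves at distance one from the origin.

\begin{theorem}\label{T3}
Suppose that $C$ is also strictly stable. Let $S$ be $S^+$ or $S^-$, and $S_\varepsilon=\varepsilon^{-1}S$. There is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.

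(i) There is a classical global minimizer whose level sets are normal graphs over all of $S_\varepsilon$ of functions $t+O(|x|^{\sigma-1})$, uniformly in $\varepsilon$.

(ii) Let $u$ be a nonconstant classical solution of \eqref{FB}, and let $\bar x$ denote a point of $S_\varepsilon$ nearest to $x$. Assume that
\begin{equation}\label{close}
|x-\bar x|/|x|+|\nabla u(x)-\nu(\bar x)|,\qquad x\in\overline{\Omega_u},
\end{equation}
is at most $\varepsilon_0$ and tends to zero at infinity. Then $u$ is a global minimizer. If $u$ is tame, no other element of $\cM$ has the parameters $a(u)$.
\end{theorem}

In its layer, the solution $u_\varepsilon$ of \cite[Section 2]{LWW} differs from the signed distance to $S_\varepsilon$ by a function whose local $C^2$ norm is $O(\varepsilon)$ and decays at infinity. So (ii) proves the conjecture of \cite{LWW}.

\begin{theorem}\label{T4}
Let $C$ be an area minimizing cone over a product $S^p\times S^q$. Let $\cF$ be the set of global minimizers asymptotic to $C$ with $f_u\to0$. Then every global minimizer asymptotic to $C$ is a translate of a member of $\cF$. The set $\cF$ is totally ordered and its members are $O(p+1)\times O(q+1)$ invariant. The map $a_1:\cF\to\R$ is onto, and outside a bounded countable set each value is taken exactly once.
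\end{theorem}

For the Simons cone $\{|x'|=|x''|\}\subset\R^m\times\R^m$ the parameter is given by $f_u=a_1\zeta_1+o(\zeta_1)$. When $m$ is large there are no exceptional values.

\begin{theorem}\label{T5}
There is $m_0$ such that, for the Simons cone with $m\ge m_0$, each $a\in\R$ is the parameter of exactly one $U_a\in\cF$. The $U_a$ depend continuously on $a$, their graphs foliate $\R^{2m}\times(-1,1)$, and $U_{-a}(x',x'')=-U_a(x'',x')$. There is $a_*>0$ such that $U_a$ is classical for $|a|\ne a_*$, while the free boundary of $U_{\pm a_*}$ is singular at the origin and nowhere else.
\end{theorem}

Singular minimizing cones of the one-phase problem are known \cite{DJ,FTW}. To our knowledge, $U_{\pm a_*}$ are the first global minimizers of $J$ shown to have a singular free boundary. We expect Theorem \ref{T5} to hold for all $m\ge4$, but we do not prove this. In $\R^8$ our results are Theorems \ref{T1}--\ref{T4}. Nor do we treat cones which are not strictly minimizing or have a singular link.

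\medskip

We now describe the proofs. We use $u$ as a coordinate, as in the hodograph transform of \cite{KN}. Then \eqref{FB} becomes a Neumann problem on the product of a hypersurface with $[-1,1]$. We solve it to high order near infinity, which produces the $I$ parameters. A family of barriers, made of a piece of a leaf and a rapidly decaying tail, forces minimizers in large balls to follow the approximate solution.

The minimal surface counterpart of this existence theory is due to Chan \cite{Ch}. Barriers in Fermi coordinates were used for \eqref{FB} in \cite{Kam}, and the scheme of sweeping and minimizing in balls comes from \cite{LWW,LWW2}. Ordering is obtained by exchanging the maximum and minimum of two minimizers, as in \cite{LS}.

For Theorem \ref{T5} we pass to the variables $\frac12(|x'|^2-|x''|^2)$ and $|x'||x''|$ (compare \cite{PS}). We use the convexity of the Dirichlet integral in hodograph variables, an idea going back to Friedrichs \cite{Fr}. The rest of the energy is not convex. We control it by a Hardy inequality along the level curves, which follows from maximum principles for their slope and for the stream function.

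\section{Preliminaries}

Large and small positive constants are denoted by $K$ and $c$. Hypersurfaces are oriented like $C$. We write $H_\Gamma=-\operatorname{div}\nu$ for the mean curvature, $L_\Gamma=\Delta_\Gamma+|A|^2$ for the Jacobi operator, and $\Gamma_\varphi$ for the normal graph of $\varphi$ over $\Gamma$.

\subsection{The cone and its leaves}

We use the following results of Hardt and Simon \cite{HS}. The leaves $S^\pm$ are smooth and area minimizing, and $x\cdot\nu\neq0$ on them. An area minimizing boundary contained in $\overline{E^\pm}$ is $C$ or a dilate of $S^\pm$. Strict minimality is equivalent to $S^\pm$ being, far out, graphs over $C$ of functions $\pm(c_\pm+o(1))\zeta_1$ with $c_\pm>0$. Note that $\beta_1<0$, $\mu\ge5/2$ and $r^\mu\zeta_1\to\infty$.

For a function of $y\in C$, and possibly of $t\in[-1,1]$, put
\[
[\varphi]_j=\sum_{i+i'\le j}r^i|\nabla^i\partial_t^{i'}\varphi| .
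\]

\begin{definition}
The class $\cO^\beta$ consists of the smooth functions, defined for large $r$, with $[\varphi]_j=O(r^\beta)$ for all $j$. An \emph{end} is the normal graph over $C\cap\{r>r_0\}$ of a function $f$ with $[f]_j=o(r)$ for all $j$. It is \emph{tame} if $f\in\cO^\beta$ for some $\beta<1$.
\end{definition}

We identify functions on a graph with functions on its base, and increase $r_0$ whenever necessary. By interpolation, a function in $\cO^1$ which is $O(r^\beta)$ lies in $\cO^{\beta'}$ for all $\beta'>\beta$. If $[\varphi]_2\le cr$, then
\begin{equation}\label{mc}
H_{\Gamma_\varphi}=H_\Gamma+L_\Gamma\varphi+O(r^{-3}[\varphi]_2^2).
\end{equation}
The remainder is in $\cO^{2\beta-3}$ when $\varphi\in\cO^\beta$ with $\beta<1$. If moreover $\Gamma$ is tame, the graph functions of $\Gamma_\varphi$ and $\Gamma$ over $C$ differ by $\varphi+\cO^{\beta-\delta}$ for some $\delta>0$.

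The \emph{indicial roots} are the numbers $\beta_j$ and $-2\mu-\beta_j$. They are the degrees of the Jacobi fields of $C$ obtained by separating variables, logarithms being ignored. If $\beta$ is not an indicial root, $L_C$ is an isomorphism between the H\"older spaces on $C\setminus\{0\}$ with weights $r^\beta$ and $r^{\beta-2}$ (see \cite{CHS,LM}). Far out, $L_\Gamma$ is a small perturbation of $L_C$. So for such $\beta$ we have:

\begin{itemize}
\item[(L1)] On any end $\Gamma$, every element of $\cO^{\beta-2}$ equals $L_\Gamma\varphi$ for some $\varphi\in\cO^\beta$.
\item[(L2)] If $\varphi\in\cO^{\beta'}$ and $L_C\varphi\in\cO^{\beta-2}$, then $\varphi$ is the sum of an element of $\cO^\beta$ and of Jacobi fields with degrees in $(\beta,\beta']$.
\end{itemize}

\subsection{Facts about minimizers}

Minimizers of $J$ satisfy uniform interior Lipschitz bounds, and their locally uniform limits are minimizers. Where $\pm u>0$, the function $1\mp u$ minimizes the one-phase functional. Hence it grows linearly from the closure of its positivity set, and it satisfies the free boundary condition in the viscosity sense. Where it is close to a half-space solution, it is smooth up to the free boundary and close to that solution in $C^2$. See \cite{AC,PV,Ve}.

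Let $u_j$ be global minimizers and $R_j\to\infty$. Along a subsequence, $u_j(R_j\,\cdot)\to\chi_E-\chi_{E^c}$, where $E$ minimizes perimeter, and $\Omega_{u_j}/R_j\to\partial E$ locally in the Hausdorff distance \cite{CC,PV}.

We also need the improvement of flatness \cite{Sa,Va}. There are $0<\eta_1<\eta_2<1$ and $\varepsilon_1>0$ with the following property. Suppose that $u(0)=0$ and that, in the cylinder of size $l$ with axis $e$, we have $\pm u>0$ for $\pm x\cdot e>\theta$, where $1\le\theta\le\varepsilon_1l$. Then the same holds with $\eta_2l$, $\eta_1\theta$ and some $e'$. Moreover, a global minimizer with $\pm u>0$ in $\{\pm x\cdot e>\theta\}$ is one dimensional.

\begin{lemma}\label{conv}
In the situation above, let $x_j\in\overline{\Omega_{u_j}}$, and let $x_j/R_j$ converge to a regular point $x$ of $\partial E$. Then $u_j$ is classical near $x_j$ for large $j$, and $\nabla u_j(x_j)\to\nu(x)$.
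\end{lemma}

\begin{proof}
By linear growth, $u_j$ has a zero $x_j'$ at bounded distance from $x_j$. Given $\varepsilon>0$, the zero set is $\varepsilon$-flat in the direction $e=\nu(x)$ at a scale $cR_j$. We iterate the improvement of flatness, replacing $\theta$ by $1$ when it drops below $1$. Down to scale $l$ the total tilt is at most $K(\varepsilon+1/l)$. Hence $\pm u_j(x_j'+y)>0$ for $\pm y\cdot e>K(1+\varepsilon|y|)$ and $|y|\le cR_j$. As $\varepsilon$ is arbitrary, $u_j(x_j'+\cdot)$ converges to the one dimensional solution with direction $e$. The regularity of flat free boundaries completes the proof.
\end{proof}

\section{Approximate solutions near infinity}

\subsection{The equation of the level sets}

Let $(y,z)$ be Fermi coordinates around $\Gamma$. A function $h(y,t)$ with $h_t>0$ \emph{describes} the function $w$ given by $w(y+h(y,t)\nu(y))=t$, with $w=1$ above this layer and $w=-1$ below it. We call $h(\cdot,t)$ the height of $\Gamma_t(w)$. A subscript $z$ refers to the parallel hypersurface at distance $z$, so that $H_z=H_\Gamma+z\operatorname{tr}(A^2(1-zA)^{-1})$. With $z=h$ in the coefficients, implicit differentiation gives
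\[
-h_t\Delta w=P:=H_z+\Delta_zh-\frac{2\langle\nabla h,\nabla h_t\rangle_z}{h_t}+\frac{(1+|\nabla h|_z^2)h_{tt}}{h_t^2},
\]
and $|\nabla w|=(1+|\nabla h|_z^2)^{1/2}/h_t$. Let $B_\pm$ be the value of $h_t-(1+|\nabla h|_z^2)^{1/2}$ at $t=\pm1$. We write $h=t+k$ and $\cR(\Gamma,k)=(P,B_+,B_-)$. Then \eqref{FB} reads $\cR=0$.

\begin{definition}
A \emph{pair} $(\Gamma,k)$ consists of an end $\Gamma$ and a function $k\in\cO^{-2}$ with $k(\cdot,0)=0$. It is a \emph{model} if $\cR(\Gamma,k)\in\cO^{-\mu-5/2}$.
\end{definition}

For any pair, $P-H_\Gamma$ and $B_\pm$ lie in $\cO^{-2}$.

\begin{lemma}\label{pert}
Let $(\Gamma,k)$ be a pair, $[\varphi]_3\le cr$ and $[l]_2\le c$. Then
\[
\cR(\Gamma_\varphi,k+l)-\cR(\Gamma,k)=\big(H_{\Gamma_\varphi}-H_\Gamma+l_{tt},\ l_t(\cdot,1),\ l_t(\cdot,-1)\big)+\mathcal E,
\]
where $|\mathcal E|\le K(r^{-3}[\varphi]_3+r^{-2}[l]_2+[l]_2^2)$. If $\varphi\in\cO^\beta$ and $l\in\cO^{\beta'}$, with $\beta<1$ and $\beta'\le-2$, then $\mathcal E\in\cO^{\beta-3}+\cO^{\beta'-2}$.
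\end{lemma}

\begin{proof}
The expressions $r^2(P-H_\Gamma-k_{tt}/h_t^2)$ and $r^2(B_\pm-k_t)$ are smooth functions, with bounded derivatives, of the rescaled metric and its first derivatives, of $rA$ and $r^2\nabla A$, and of the derivatives of $k$ occurring in $[k]_2$. Passing to $\Gamma_\varphi$ changes the geometric quantities by $O(r^{-1}[\varphi]_3)$. Replacing $k$ by $k+l$ changes $k_{tt}/h_t^2$ by $l_{tt}+O((r^{-2}+[l]_2)[l]_2)$. The mean value formula gives the bound, and it can be differentiated.
\end{proof}

The point labelled $(y,t)$ for $(\Gamma_\varphi,k+l)$ has the following Fermi coordinates with respect to $\Gamma$:
\begin{equation}\label{height}
\big(y+O(|\nabla\varphi|),\ \ t+k+l+\varphi+O(|\nabla\varphi|^2)\big).
\end{equation}
This expansion can also be differentiated.

\begin{lemma}\label{model}
Let $(\Gamma,k)$ be a pair with $\cR\in\cO^{\beta-2}$, where $\beta<1$ is not an indicial root. Then there is a model $(\Gamma_\varphi,k')$ with $\varphi\in\cO^\beta$. In particular, for every minimal end $M$ there is a model $(M_\varphi,k')$ with $\varphi\in\cO^{\sigma-1}$.
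\end{lemma}

\begin{proof}
Put $q=\frac12(B_+-B_--\int_{-1}^1P\,dt)$. By (L1) we solve $L_\Gamma\varphi=q$ with $\varphi\in\cO^\beta$. By the choice of $q$ we can solve
\[
l_{tt}=-P-q,\qquad l_t(\cdot,\pm1)=-B_\pm,\qquad l(\cdot,0)=0 .
\]
Since $H_\Gamma$ cancels in $P+q$, we have $l\in\cO^{\beta-2}\cap\cO^{-2}$. Lemma \ref{pert} and \eqref{mc} give $\cR(\Gamma_\varphi,k+l)\in\cO^{\beta-3}+\cO^{2\beta-3}$. The exponent has improved by $\min\{1,1-\beta\}$, so finitely many such steps give a model. On a minimal end we start from $k=|A|^2(t/2-t^3/6)$, for which $\cR\in\cO^{-3}$.
\end{proof}

\begin{lemma}\label{diff}
Let $(\Gamma,k)$ and $(\Gamma_\varphi,k')$ be models with tame ends. For some $\delta\in(0,1/4]$, either $\varphi\in\cO^{-\mu-\delta}$, or $\varphi\in\zeta+\cO^{\beta-\delta}$ for a nonzero Jacobi field $\zeta$ of degree $\beta\in[-\mu,1)$.

If $\varphi\in\cO^\beta$ with $-\mu-\frac14\le\beta<0$, the heights over $\Gamma$ of corresponding level sets differ by $\varphi+\cO^{\beta-1}$.
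\end{lemma}

\begin{proof}
Let $\varphi\in\cO^\beta$ with $-\mu-\frac14\le\beta<1$, and let $l=k'-k\in\cO^{\beta'}$ with $\beta'\le-2$. By Lemma \ref{pert}, $H_{\Gamma_\varphi}-H_\Gamma+l_{tt}$ and $l_t(\cdot,\pm1)$ lie in $\cO^{\beta-9/4}+\cO^{\beta'-2}$. Integrating in $t$, we find that first $H_{\Gamma_\varphi}-H_\Gamma$, and then $l$, lie in this class. Iterating on $\beta'$ puts both in $\cO^{\beta-9/4}$. With \eqref{height} this proves the last assertion.

By \eqref{mc} and tameness we now have $L_C\varphi\in\cO^{\beta-2-\delta}$, where $\delta>0$ does not deteriorate when $\beta$ decreases. We apply (L2) repeatedly, until a Jacobi field of degree at least $-\mu$ appears or the exponent falls below $-\mu$.
\end{proof}

\subsection{Minimizers are described by models}

We need derivative estimates which are uniform in the width of the domain. Estimates of second order were proved in \cite{An}.

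\begin{lemma}\label{thin}
For every $j$ there are $\delta,K>0$ with the following property. Let $R\ge2$, and let $h$ describe a classical solution over a flat disc $B_R'$. Write $D=(\nabla,\partial_t)$ and assume $|Dh-(0,1)|\le\delta$. Then $|\nabla^i\partial_t^{i'}Dh|\le KR^{-i}$ in $B'_{R/2}\times[-1,1]$ for $i+i'\le j$.
\end{lemma}

\begin{proof}
The function $h$ is a critical point, with free boundary values at $t=\pm1$, of $\int F(Dh)$, where $F=(1+|\nabla h|^2)/h_t+h_t$. Note that $D^2F(0,1)=2\,\mathrm{Id}$. For $i\ge1$, the function $v=\nabla^ih$ satisfies
\[
\operatorname{div}(D^2F(Dh)Dv+f_i)=0
\]
with the conormal condition at $t=\pm1$. Here $f_i$ is a sum of bounded multiples of products of the $D\nabla^{i'}h$, $1\le i'<i$, whose orders $i'$ add up to $i$.

Repeated even reflection extends the equation to $B'_R\times\R$, with coefficients within $K\delta$ of $2\,\mathrm{Id}$. For fixed $p<\infty$ and small $\delta$, the interior estimate of Meyers \cite{Me} gives $\|Dv\|_p\le K(R^{-1}\|v\|_p+\|f_i\|_p)$. These are averaged norms on nested cylinders of size comparable to $R$. By induction and H\"older's inequality, $\|D\nabla^ih\|_p\le KR^{-i}$. The equation expresses $h_{tt}$ through $Dh$ and $\nabla Dh$, so the $t$-derivatives obey the same bounds. We conclude by the Sobolev inequality in the variables $(y/R,t)$.
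\end{proof}

\begin{proposition}\label{end}
Outside a ball, a global minimizer $u$ asymptotic to $C$ is classical and is described by a pair $(\Gamma,k)$ with $\cR=0$ and $H_\Gamma\in\cO^{-3}$.
\end{proposition}

\begin{proof}
By Lemma \ref{conv}, $u$ is classical far out, $\Omega_u$ lies within $o(r)$ of $C$, and $\nabla u$ approaches the normal of $C$. So Lemma \ref{thin} applies in a cylinder of radius $c|x|$ around any distant $x\in\Omega_u$. It shows that $\Gamma=\Gamma_0(u)$ is an end and that the heights over $\Gamma$ belong to $\cO^0$.

The equation $P=0$ now gives $\partial_t(1/h_t)\in H_\Gamma+\cO^{-2}$, and $B_\pm=0$ gives $1/h_t\in1+\cO^{-2}$ at $t=\pm1$. Integrating in $t$, we get $H_\Gamma,k\in\cO^{-2}$. Then $H_\Gamma+t|A|^2+k_{tt}$ and $k_t(\cdot,\pm1)$ lie in $\cO^{-3}$. A second integration gives $H_\Gamma\in\cO^{-3}$.
\end{proof}

\section{Minimizers with a prescribed end---Proof of Theorem \ref{T1}}

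\subsection{Barriers}

The function $w$ described by $(\Gamma,k)$ is a \emph{strict subsolution} if $P<0$ and $\pm B_\pm>0$. This means that $\Delta w>0$ in the layer, $|\nabla w|<1$ on $\Gamma_1(w)$ and $|\nabla w|>1$ on $\Gamma_{-1}(w)$. We discuss only lower barriers. Upper barriers are obtained by changing the signs of $u$ and $\nu$.

\begin{lemma}\label{sweep}
Let $u$ minimize $J$ in $B_R$ and coincide outside $B_R$ with a Lipschitz function $w_*$ defined near $\R^n\setminus B_R$. Let $w_s$, $s_0\le s\le s_1$, have level sets depending continuously on $s$, each $w_s$ being locally the maximum of two strict subsolutions. Assume that near $\R^n\setminus B_R$ we have $w_s\le w_*$ and $\Gamma_t(w_s)\cap\Gamma_t(w_*)=\emptyset$ for all $s,t$. If $w_{s_1}\le u$, then $w_{s_0}\le u$.
\end{lemma}

\begin{proof}
Otherwise we lower $s$ until the inequality is about to fail. We find a strict subsolution $w$, a level $t$ and a point $x\in\overline{B_R}\cap\Gamma_t(w)\cap\Gamma_t(u)$ such that $w\le u$ near $x$. If $t<1$, the hypothesis forces $x\in B_R$. This contradicts the maximum principle when $|t|<1$, and the viscosity condition when $t=-1$.

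Let $t=1$. If $x\in\partial B_R$, then $w_*\equiv1$ near $x$. So in any case we are allowed to increase $u$ near $x$. Extend $1-w$ smoothly from the layer and add $c|y-x|^2-\delta$, with $0<\delta\ll c$. Call the result $f$. In a small ball around $x$ we have $\Delta f<0$ and $|\nabla f|\le\kappa\, e\cdot\nabla f/|\nabla f|$, for a unit vector $e$ and some $\kappa<1$. The function $d=(1-u-f^+)^+$ has compact support in this ball and is not identically zero. Integrating by parts,
\[
J(u)-J(u+d)\ge\int_{f>0}|\nabla d|^2-2\int_{f=0}|\nabla f|\,d+\int_{f<0}\big(|\nabla d|^2+\chi_{\{d>0\}}\big).
\]
Since $\int_{f=0}|\nabla f|\,d\le\kappa\int_{f<0}e\cdot\nabla d$, the right side is positive. This contradicts minimality.
\end{proof}

Our subsolutions are made by the following rule. Let $(\Gamma,k)$ be a pair. Let $\varphi,\theta>0$ satisfy $[\varphi]_3\le K\varphi\le cr$, $[\theta]_2\le K\theta$, $\theta\le K\varphi/r^2$, and
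\begin{equation}\label{rule}
H_{\Gamma_\varphi}-H_\Gamma\le-\theta,\qquad r^{-3}\varphi+|\cR(\Gamma,k)|\le c\,\theta .
\end{equation}
By Lemma \ref{pert}, $(\Gamma_\varphi,k+\theta t^2/4)$ then describes a strict subsolution where $r$ is large. By \eqref{height}, its heights over $\Gamma$ are $t+k+(1+O(r^{-1}))\varphi$.

Fix $\omega_0\in\Sigma$ and normalize $\psi_1(\omega_0)=1$.

\begin{definition}
A \emph{gauge} on an end $\Gamma$ is a positive function $\eta$ such that $L_\Gamma\eta\le Kr^{-2-\delta}\eta$ for some $\delta\in(0,1/4]$, and $\eta(\rho\,\cdot)/\eta(\rho\omega_0)\to r^{-\mu}\psi_1$ in $C^\infty_{loc}(C\setminus\{0\})$ as $\rho\to\infty$.
\end{definition}

A gauge satisfies $r\partial_r\log\eta\to-\mu$. It remains a gauge on $\Gamma_\varphi$ if $\varphi\in\cO^0$.

\begin{lemma}\label{gauge}
If $C$ is strictly stable or $\Gamma$ is tame, then $r^{-\mu}\psi_1$ is a gauge. In all cases, stable minimal ends and the ends of Proposition \ref{end} have a gauge.
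\end{lemma}

\begin{proof}
The first assertion follows from $L_C(r^{-\mu}\psi_1)=-(\mu^2+\lambda_1)r^{-\mu-2}\psi_1$. For the second we may assume $\mu^2+\lambda_1=0$. In both cases, for $\xi$ supported far out,
\[
\int_\Gamma(|A|^2-Kr^{-3})\xi^2\le\int_\Gamma(1+K/r)|\nabla\xi|^2 .
\]
For a minimizer this follows from the stability inequality $\int_{\Omega_u}(|D^2u|^2-|\nabla|\nabla u||^2)\xi^2\le\int_{\Omega_u}|\nabla u|^2|\nabla\xi|^2$ (see \cite{CFFS}), with $\xi$ constant along the normals.

By \cite{FS}, the equation $\operatorname{div}((1+K/r)\nabla\eta)+(|A|^2-Kr^{-3})\eta=0$ has a positive solution. The Harnack and Schauder estimates give $|L_\Gamma\eta|\le Kr^{-3}\eta$. They also show that the normalized dilates of $\eta$ subconverge to positive Jacobi fields on $C\setminus\{0\}$. The $\psi_1$-component of such a field is $(c_1+c_2\log r)r^{-\mu}$, and positivity forces $c_2=0$. Positivity also bounds each other component by a multiple of $r^{-\mu}$ on $(0,\infty)$, so these vanish.
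\end{proof}

\begin{proposition}\label{fill}
Let $(\Gamma,k)$ be a model with a gauge $\eta$. There is a global minimizer asymptotic to $C$ whose level sets have heights $t+k+O(\eta)$ over $\Gamma$.
\end{proposition}

\begin{proof}
We construct a barrier $w_\rho$ for every large $\rho$.

\emph{The outer piece.} Let $\eta_\rho=\rho\eta/\eta(\rho\omega_0)$. For $r\ge2\rho$ and a small constant $b>0$, put
\[
\varphi=b\,\eta_\rho\big(1-(\rho/r)^\delta\big),\qquad \theta=\tfrac14\delta^2b\,(\rho/r)^\delta r^{-2}\eta_\rho .
\]
For $F=1-(\rho/r)^\delta$ we have $\Delta_\Gamma F+2\nabla\log\eta\cdot\nabla F=-(\delta^2+o(1))(\rho/r)^\delta r^{-2}$, because $n-2-2\mu=1$. Hence $L_\Gamma\varphi\le-2\theta$ for large $\rho$. Since $\eta_\rho\le K\rho$, the remainder in \eqref{mc} is at most $\theta$ once $b$ is fixed small enough. Moreover $r^{-3}\varphi\le K\theta/\rho$. Finally $\eta_\rho\ge c\rho(\rho/r)^{\mu+1/4}$, so that $\theta\ge c\rho^{\mu+3/2}r^{-\mu-5/2}$. Thus \eqref{rule} holds for large $\rho$ and gives a strict subsolution $w^{out}$. As $\rho\to\infty$, its layer divided by $\rho$ converges to the graph over $C$ of $g=b\,r^{-\mu}(1-r^{-\delta})\psi_1$.

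\emph{The inner piece.} Fix $\lambda$ so small that $\lambda S^+$ is a graph for $r\ge2$ and lies strictly below $g$ for $2\le r\le5$. Since $r^\mu\zeta_1\to\infty$, it lies strictly above $g$ for $\Lambda-1\le r\le \Lambda+2$, if $\Lambda$ is large. This is where strict minimality is used.

The compact piece $\lambda S^+\cap\overline{B_{\Lambda+2}}$ carries the positive Jacobi field $x\cdot\nu$, so $Lf=-1$ is solvable on it. The graph $N$ of a small multiple of $f$ has $H_N\le-c<0$. It stays in $E^+$ and keeps its position relative to $g$. For large $\rho$, the data $(\rho N,ct^2/(4\rho))$ describe a strict subsolution $w^{in}$ in $B_{(\Lambda+1)\rho}$.

We set $w_\rho=w^{in}$ for $|x|\le4\rho$, $w_\rho=w^{out}$ for $|x|\ge \Lambda\rho$, and $w_\rho=\max\{w^{in},w^{out}\}$ for $3\rho\le|x|\le(\Lambda+1)\rho$. These definitions agree on the overlaps when $\rho\ge\rho_0$.

\emph{Minimization.} Let $w_*$ be the function described by $(\Gamma,k)$. For large $R$ let $u_R$ minimize $J$ in $B_R$, with $u_R=w_*$ outside. The level sets of $w_\rho$ lie strictly above those of $w_*$, and $w_\rho=-1$ in $B_{c\rho}$. So Lemma \ref{sweep}, starting from $\rho>R/c$, gives $w_{\rho_0}\le u_R$. Likewise $u_R\le w^{\rho_0}$, where $w^\rho$ is the upper barrier. A subsequence of $u_R$ converges to a global minimizer $u$ with
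\begin{equation}\label{trap}
w_{\rho_0}\le u\le w^{\rho_0}.
\end{equation}
This implies the assertion.
\end{proof}

\begin{remark}\label{unif}
The same sweeping proves \eqref{trap} for every global minimizer with heights $t+k+o(\eta)$. If $C$ is strictly stable and $\eta=r^{-\mu}\psi_1$, the choice of $\rho_0$ is uniform. We only need that $r^{-1}[f]_5$ be small for $r\ge\rho_0$, where $f$ is the graph function of $\Gamma$, and that $\rho_0$ be large in terms of the bounds for $r^2[k]_3$ and $r^{\mu+5/2}|\cR|$.
\end{remark}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem \ref{T1}]
By the regularity theory for area minimizing boundaries, $M$ is a stable minimal end outside a ball. Lemmas \ref{model} and \ref{gauge} give a model $(M_\varphi,k)$ with $\varphi\in\cO^{\sigma-1}$ and a gauge $\eta=O(r^{-2})$. Propositions \ref{fill} and \ref{end} give the required minimizer.

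Conversely, let $u$ be given, with $(\Gamma,k)$ as in Proposition \ref{end}. Since $H_\Gamma\in\cO^{-3}$, repeated use of (L1) and \eqref{mc} gives an end $\Gamma'=\Gamma_\varphi$ with $\varphi\in\cO^{\sigma-1}$ and $H_{\Gamma'}\in\cO^{-\mu-5/2}$. It has a gauge $\eta$.

Apply the construction of Proposition \ref{fill} to $\Gamma'$, keeping only the hypersurfaces. The inner and outer pieces have strictly negative mean curvature, and their counterparts on the other side have strictly positive mean curvature. Minimize perimeter in $\overline{B_R}$, with the upper side of $\Gamma'$ as exterior datum. By the maximum principle, the barriers never touch the minimizing boundary as $\rho$ decreases to $\rho_0$. This includes points of $\partial B_R$, where the one-sided variations needed are admissible, as in Lemma \ref{sweep}. Letting $R\to\infty$, we obtain an area minimizing boundary $M$ which lies within $O(\eta)$ of $\Gamma'$ at infinity.
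\end{proof}

\section{Parameters and ordering---Proof of Theorem \ref{T2}}

\begin{lemma}\label{order}
Let $u,v$ be global minimizers asymptotic to $C$.

(a) If $u$ and $v$ are ordered and agree at one point of $\Omega_u$, then $u\equiv v$.

(b) Suppose that $u\le v$ outside a ball, or that $u,v$ are tame and $f_u-f_v\in\cO^{-\mu-\delta}$ for some $\delta>0$. Then $u$ and $v$ are ordered in $\R^n$.
\end{lemma}

\begin{proof}
(a) We first show that $\Omega_u$ is connected. Since $\Sigma$ is connected, there is exactly one unbounded component. Suppose there is a bounded one, and let $G$ be its union with the bounded components of its complement. Both $G$ and its complement are connected, hence so is $\partial G$. So $u$ is a constant $\pm1$ on $\partial G$. Replacing $u$ by this constant in $G$ lowers the energy, a contradiction.

The strong maximum principle now gives $u=v$ in $\Omega_u$. Then $\Omega_u$ is open and closed in $\Omega_v$, so the two sets coincide. Thus the continuous function $|u-v|$ takes only the values $0$ and $2$, and it vanishes.

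(b) We show that $\min\{u,v\}$ is a global minimizer. By (a) it then equals $u$ or $v$. In the first case this follows at once from $J(\min\{u,v\})+J(\max\{u,v\})=J(u)+J(v)$.

In the second case, let $h_u,h_v$ be the heights over $\Gamma_0(u)$ and $d=h_v-h_u$. Taking $\delta\le1/4$, Lemma \ref{diff} gives $|d|+r|Dd|\le Kr^{-\mu-\delta}$. Let $\chi$ be a cutoff function equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. The heights $h_u+\chi d^+$ and $h_v-\chi d^+$ define compact perturbations $u_R$ of $u$ and $v_R$ of $v$, equal to $\min\{u,v\}$ and $\max\{u,v\}$ in the inner region. In these coordinates the energy density is
\[
F=\big((1+|\nabla h|_z^2)/h_t+h_t\big)\det(1-hA).
\]
Its second derivatives $F_{Dh\,Dh}$, $F_{h\,Dh}$ and $F_{hh}$ are $O(1)$, $O(r^{-1})$ and $O(r^{-2})$. In the sum of the two energies the first order terms cancel. Therefore
\[
[J(u_R)-J(u)]+[J(v_R)-J(v)]\le KR^{n-1}R^{-2\mu-2-2\delta}=KR^{-2\delta}.
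\]
Both brackets are nonnegative, so $J(u_R)-J(u)\to0$. If a compact perturbation lowered the energy of $\min\{u,v\}$, then applied to $u_R$ with $R$ large it would contradict the minimality of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $(\Gamma,k)$ be a tame model and $\zeta$ a combination of the $\zeta_j$ of one degree $\beta<1$. By Lemma \ref{pert} and \eqref{mc}, $\cR(\Gamma_\zeta,k)\in\cO^{\beta-2-\delta}$ for some $\delta>0$. Lemma \ref{model} gives a tame model whose graph function exceeds that of $\Gamma$ by $\zeta+\cO^{\beta-\delta}$. For each choice of the data we fix one such model, keeping the old one if $\zeta=0$.

Start from a model obtained from $M=C$ in Lemma \ref{model}. Given $a\in\R^I$, add in this way the fields $\sum_{\beta_j=\beta}a_j\zeta_j$, in order of decreasing degree. Let $f^a$ be the graph function of the resulting model. By construction, $f^a-f^{a'}$ has the leading term stated in (i).

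Let $u\in\cM$. It is described by a tame model, and we use Lemma \ref{diff} to compare it with the successive stages of this construction. At each stage the coefficients of the largest remaining degree are determined, and after adding them the difference has lower order. Hence there is a unique $a=a(u)$ with $f_u-f^a=O(r^{-\mu})$. This proves (i). Surjectivity follows from Proposition \ref{fill} with $\eta=r^{-\mu}\psi_1$.

Suppose $a_j(u)=a_j(v)$ for $j\ge2$. By Lemma \ref{diff}, either $f_u-f_v\in\cO^{-\mu-\delta}$, or its leading term is a radial multiple of $\psi_1$. In the latter case the same lemma shows that $u,v$ are ordered outside a ball. In both cases Lemma \ref{order} shows that they are ordered in $\R^n$. A larger $a_1$ gives a smaller function. If a value of $a_1$ is taken twice, the two graphs enclose a nonempty open subset of $\R^{n+1}$. Different values give disjoint sets, so there are at most countably many such values.
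\end{proof}

\section{Minimizers from the leaves---Proofs of Theorems \ref{T3} and \ref{T4}}

In this section $C$ is strictly stable. On $S$ and $S_\varepsilon$ we use the weight $r=|x|$.

\begin{lemma}\label{super}
For $-\beta_1<\gamma\le\mu$ there is $\eta_\gamma\in\cO^{-\gamma}$ on $S$ with $\eta_\gamma\ge cr^{-\gamma}$ and $L_S\eta_\gamma\le-cr^{-\gamma-2}$ everywhere. Moreover, (L1) holds on all of $S$, with estimates, for non-indicial $\beta>-\mu$.
\end{lemma}

\begin{proof}
The Jacobi field $Z=|x\cdot\nu|$ is comparable to $r^{\beta_1}$, and $L_S(r^{-\gamma}\psi_1)\le-cr^{-\gamma-2}$ far out. Take a smooth, concave, nondecreasing function $G$ which is the identity near $0$ and constant beyond a small number. Then $ZG(r^{-\gamma}\psi_1/Z)$ extends to $S$ as a positive supersolution, which equals $r^{-\gamma}\psi_1$ outside a compact set. We add a small multiple of a compactly supported function $f$ with $L_Sf=-1$ near that set. This gives $\eta_\gamma$.

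For (L1), solve on the end and cut off. The remaining right side has compact support. We solve for it by exhaustion, with $\eta_\mu$ as a barrier.
\end{proof}

Fix $\gamma$ with $\max\{1,-\beta_1\}<\gamma<\mu$.

\begin{proposition}\label{rigid}
Let $\varepsilon_j\to0$, and let $(\Gamma^j,k_j)$ be pairs defined over all of $S_{\varepsilon_j}$, with $\Gamma^j$ the normal graph of $f_j$. Assume that for each $i$, as $j\to\infty$,
\[
\sup r^{-1}[f_j]_i\to0,\qquad \sup r^2[k_j]_i=O(1),\qquad |\cR(\Gamma^j,k_j)|\le K_0r^{-\mu-5/2}.
\]
Let $v_j$ be the minimizer given by Proposition \ref{fill}, or any global minimizer with heights $t+k_j+o(r^{-\mu})$ at infinity. Then for large $j$ the points of $\Gamma_t(v_j)$ have heights $t+k_j+O(K_0r^{-\gamma})$ over all of $\Gamma^j$, uniformly in $j$. If $K_0=0$, then $v_j$ is the function described by $(\Gamma^j,k_j)$.
\end{proposition}

\begin{proof}
Write $\varepsilon=\varepsilon_j$. By Remark \ref{unif}, $v_j$ satisfies \eqref{trap} with $\rho_0=K/\varepsilon$. So every limit of $\varepsilon\Omega_{v_j}$ is an area minimizing boundary lying within $O(r^{-\mu})$ of $S$ at infinity. For any small $s>0$, it lies between $(1-s)S$ and $(1+s)S$ outside a ball. By exchanging union and intersection, and unique continuation, it lies between them everywhere. Hence $\varepsilon\Omega_{v_j}\to S$ locally.

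On $\Gamma^j$ put $\varphi=s\varepsilon^{-1}\eta_\gamma(\varepsilon\,\cdot)$ and $\theta=c\varphi/r^2$. For a small fixed $s_1$ and large $j$, Lemma \ref{super} and \eqref{mc} show that \eqref{rule} holds whenever
\[
KK_0\varepsilon^{1+\gamma}<s\le s_1 .
\]
Let $w_s$ be the corresponding strict subsolutions. We have $w_{s_1}\le v_j$ for large $j$. Where $\varepsilon|x|$ exceeds a large constant, this follows from \eqref{trap} and $\gamma<\mu$. Elsewhere it follows from the convergence to $S$.

Since $\gamma<\mu$, Lemma \ref{sweep} applies in a large ball on each compact range of $s$. So $w_s\le v_j$ for all admissible $s$. The upper bound is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to argue along sequences.

(i) We run the iteration of Lemma \ref{model} on all of $S_\varepsilon$, starting from $k=|A|^2(t/2-t^3/6)$. At each step we invert $L_{S_\varepsilon}$ by Lemma \ref{super}. The successive hypersurfaces have heights in $\cO^{\sigma-1}$ over $S_\varepsilon$, so the use of $L_{S_\varepsilon}$ in place of their own Jacobi operators causes an error in $\cO^{\beta-3}$. We take the last exponent $\beta$ in $(-\mu,-\mu+\frac12)$. All constants are independent of $\varepsilon$, by scaling. The result satisfies the hypotheses of Proposition \ref{rigid}, which gives the heights.

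Now let $x_j\in\overline{\Omega_{v_j}}$ and apply Lemma \ref{conv} with $R_j=|x_j|$. The limit is $C$ or a dilate of $S$, and is regular on the unit sphere. Thus $v_j$ is classical and $\nabla v_j$ is uniformly close to the normal. So its level sets are graphs.

(ii) Let $u_j$ be such solutions, for which $\varepsilon_j$ and the supremum of \eqref{close} tend to zero. The proof of Proposition \ref{end} applies around every point of $\Omega_{u_j}$, with uniform constants. By interpolation, the pairs describing $u_j$ satisfy the hypotheses of Proposition \ref{rigid} with $K_0=0$. Hence $u_j$ is the minimizer given by Proposition \ref{fill}. In the tame case, Lemma \ref{diff} shows that any minimizer with the same parameters has heights $t+k_j+o(r^{-\mu})$. So it also equals $u_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
These cones are strictly stable and strictly minimizing \cite{HS,Lin}. For them $I=n+1$ and $\beta_2=\dots=\beta_{n+1}=0$. So $\cF$ is the subset of $\cM$ where $a_2=\dots=a_I=0$, and Theorem \ref{T2} applies to it.

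By Simon and Solomon \cite{SS}, an area minimizing boundary asymptotic to $C$ is a translate of $C$ or of a dilate of $S^\pm$. So by Theorem \ref{T1} every global minimizer asymptotic to $C$ has a translate in $\cF$. If $u\in\cF$ and $g\in O(p+1)\times O(q+1)$, then $u$ and $u\circ g$ are ordered and have the same integral on centered balls. Hence they coincide.

It remains to prove uniqueness for large $|a_1|$. Let $u_j\in\cF$ with $a_1(u_j)\to+\infty$; the other sign is similar. The minimizers of Theorem \ref{T3}(i) belong to $\cF$. Comparison with them shows that $\varepsilon_j^{-1}:=\operatorname{dist}(0,\Omega_{u_j})\to\infty$.

Let $R_j\ge\varepsilon_j^{-1}$. Since $u_j\le u_1$ for large $j$, every limit of $\Omega_{u_j}/R_j$ lies in $\overline{E^+}$. Its distance from the origin is $\lambda=\lim(\varepsilon_jR_j)^{-1}$. So it is $\lambda S^+$, or $C$ if $\lambda=0$. By Lemma \ref{conv}, $u_j$ satisfies the hypotheses of Theorem \ref{T3}(ii) for large $j$, and uniqueness follows.
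\end{proof}

\section{The foliation for Simons cones---Proof of Theorem \ref{T5}}

Let $s_1=|x'|$, $s_2=|x''|$, $E^+=\{s_1>s_2\}$ and $p=m-1$. The principal curvatures of $C$ are symmetric about zero. So the iteration of Lemma \ref{model} on $C$ keeps $k$ radial and odd in $t$, with $q=0$ at each step. The initial model may therefore be taken with $\Gamma=C$. Then $f_u=a_1\zeta_1+o(\zeta_1)$ on $\cF$, and the reflection $u\mapsto-u(s_2,s_1)$ changes the sign of $a_1$.

In this section $m$ is large and $r=|x|$. \emph{The constants $K$, $c$ and those implicit in $\asymp$ are independent of $m$ and of the minimizers.}

\subsection{Slope and flux estimates}

\begin{lemma}\label{mono}
Every $u\in\cF$ is classical outside the origin. The smooth functions $\phi_1=u_{s_1}/s_1$ and $\phi_2=-u_{s_2}/s_2$ are positive in $\overline{\Omega_u}$, the origin being excluded if it is a free boundary point. For each sign, at most one $u\in\cF$ has $0\in\Gamma_{\pm1}(u)$.
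\end{lemma}

\begin{proof}
Outside a ball $u$ is nondecreasing in $s_1$, by Proposition \ref{end}. Let $u^\lambda$ be its reflection in $\{x_1=\lambda\}$, $\lambda>0$. Consider the function equal to $\max\{u,u^\lambda\}$ for $x_1>\lambda$ and to $\min\{u,u^\lambda\}$ for $x_1<\lambda$. It agrees with $u$ outside a ball and has the same energy. By Lemma \ref{order} it equals $u$. Hence $u_{s_1}\ge0$, and likewise $u_{s_2}\le0$.

At a free boundary point with $s_1s_2>0$, a blow-up is a minimizing one-phase cone in two variables, so it is flat \cite{AC,Ve}. If exactly one $s_i$ vanishes, the blow-up is axially symmetric and monotone along its axis. It is therefore positive around one half-axis. A one-homogeneous, axially symmetric harmonic function which is regular on a half-axis is linear. So this blow-up is also flat.

The function $\phi_1$ is harmonic when regarded as an invariant function on $\R^{m+2}\times\R^m$. On the free boundary $N=\nabla u$ is an eigenvector of $D^2u$, so $\partial_N\phi_1=(u_{NN}-\phi_1)\phi_1$. The strong maximum principle and Hopf's lemma give $\phi_1>0$. The same applies to $\phi_2$.

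By Lemma \ref{order}(a) and Hopf's lemma, the sets $\Gamma_1$ of two distinct members of $\cF$ have no common regular point. By \cite[Theorem 1.1]{ESV}, ordered one-phase minimizers with this property have disjoint free boundaries. The same holds for $\Gamma_{-1}$.
\end{proof}

\begin{lemma}\label{slope}
If $u\in\cF$ is classical, then $1/11\le\phi_2/\phi_1\le11$.
\end{lemma}

\begin{proof}
Write $\nabla u=e^gN$, with $N=(\sin\alpha,-\cos\alpha)$ and $T=(\cos\alpha,\sin\alpha)$ in the $(s_1,s_2)$ plane. Since $|\nabla u|^2$ is subharmonic and tends to $1$ at infinity, $g\le0$. Put
\[
\kappa_1=\frac{\sin\alpha}{s_1},\quad\kappa_2=\frac{\cos\alpha}{s_2},\quad \tau=\log\frac{s_2}{s_1},\quad y=\log\frac{\phi_2}{\phi_1}=\log\frac{\kappa_2}{\kappa_1}=-\tau-\log\tan\alpha,
\]
and $\kappa_0=\kappa_2\sin^2\alpha-\kappa_1\cos^2\alpha$. Because $\nabla u$ has zero curl and divergence,
\begin{equation}\label{cr}
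\begin{aligned}
&g_T=\alpha_N=(\kappa_1+\kappa_2-y_N)\sin\alpha\cos\alpha,\\
&g_N=p(\kappa_2-\kappa_1)-\alpha_T,\qquad \alpha_T=-\kappa_0-y_T\sin\alpha\cos\alpha,\\
&\nabla g\cdot\nabla\tau=(\kappa_1+\kappa_2-y_N)\kappa_0-(\kappa_1+\kappa_2)g_N .
\end{aligned}
\end{equation}
Let $\mathcal L=\Delta+2\nabla g\cdot\nabla$, with the Laplacian of $\R^{2m}$. Bochner's formula gives $\mathcal Lg=|\nabla g|^2+|\nabla\alpha|^2+p(\kappa_1^2+\kappa_2^2)$. From $\Delta u_{s_i}=p\,u_{s_i}/s_i^2$ we get
\[
\mathcal L\log\tan\alpha=p(s_1^{-2}-s_2^{-2})-\cos2\alpha\,|\nabla\log\tan\alpha|^2 .
\]
Since $\Delta\tau=(p-1)(s_2^{-2}-s_1^{-2})$, it follows that
\[
\mathcal Ly=2(\kappa_2^2-\kappa_1^2)-2\nabla g\cdot\nabla\tau+\cos2\alpha\,(2\nabla\tau+\nabla y)\cdot\nabla y .
\]
This identity and \eqref{cr} extend to the axes by continuity.

Consider $F=y+\frac5p(1-e^{g/4})$. It tends to $0$ at infinity. If $0\in\Omega_u$, then $y(0)=0$ by harmonicity. Suppose $\sup F>\log10+5/p$. Then the supremum is attained at a point other than the origin, where $\kappa_2>10\kappa_1$. Put $b=\frac5{4p}e^{g/4}$, so that $\nabla F=\nabla y-b\nabla g$. The constants in the $O$-terms below are absolute.

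Suppose the point is on the free boundary. There $g=g_T=y_T=0$, so \eqref{cr} gives $y_N=\kappa_1+\kappa_2$ and $g_N=p(\kappa_2-\kappa_1)+O(\kappa_2)>0$. As $g\le0$ inside, $N$ is the outer normal, and $F_N\ge0$. But $F_N=\frac14(9\kappa_1-\kappa_2)+O(\kappa_2/p)<0$.

Suppose the point is interior. Then $\nabla y=b\nabla g$, and \eqref{cr} gives
\[
|\nabla\alpha|+|\nabla y|+|g_T|=O(\kappa_2),\qquad g_N=p(\kappa_2-\kappa_1)+O(\kappa_2).
\]
We have $\mathcal LF-2\cos2\alpha\,\nabla\tau\cdot\nabla F\le0$. This holds also on an axis $s_i=0$, where the second term, with its sign, becomes $2F_{s_is_i}$. On the other hand, the same expression equals
\begin{align*}
&2(\kappa_2^2-\kappa_1^2)-2(1-b\cos2\alpha)\nabla g\cdot\nabla\tau+\big(b^2\cos2\alpha-\tfrac b4\big)|\nabla g|^2-b\,\mathcal Lg\\
&\qquad\ge2p(\kappa_2^2-\kappa_1^2)-\tfrac{25}{16}p(\kappa_2-\kappa_1)^2-O(\kappa_2^2),
\end{align*}
which is positive for large $p$.

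Both cases are impossible, so $e^y\le10e^{5/p}\le11$. The lower bound follows by reflection.
\end{proof}

We now use the conformal variables $X=(s_1^2-s_2^2)/2$ and $Y=s_1s_2$. Then $r^2=2\sqrt{X^2+Y^2}\ge2Y$, and \eqref{FB} becomes $\operatorname{div}(Y^p\nabla u)=0$, with $u_X^2+u_Y^2=r^{-2}$ on the free boundary. We have
\[
u_X=(s_1^2\phi_1+s_2^2\phi_2)/r^2>0,\qquad u_Y=Y(\phi_1-\phi_2)/r^2 .
\]
So the level curves are graphs $X=X(t,Y)$ over $Y>0$. Put $v=(1,X_Y)/X_t=(u_X,-u_Y)$. The equations take the form
\begin{equation}\label{EL}
\partial_Y(2Y^pX_Y/X_t)=\partial_t(Y^p|v|^2),\qquad |v|^2=r^{-2}\ \text{ at }t=\pm1 .
\end{equation}

\begin{lemma}\label{flux}
Let $u\in\cF$ be classical, or a limit of classical members of $\cF$. Then $|X_Y|\le5$, and there is a locally Lipschitz function $\vartheta(t,Y)$ with
\[
\vartheta\asymp1/X_t,\qquad Y\partial_Y\log(Y^m\vartheta)\ge cm,\qquad |\partial_t\log\vartheta|\le KmX_t/Y .
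\]
\end{lemma}

\begin{proof}
These estimates pass to limits, because the convergence is smooth for $Y>0$. So let $u$ be classical. By Lemma \ref{slope}, $|X_Y|\le5$ and $u_X\asymp\phi_1\asymp\phi_2$. Integrating along the level curves, define
\[
\Psi(t,Y)=\int_0^Y\xi^p\,\frac{1+X_Y^2}{X_t}(t,\xi)\,d\xi\asymp\int_0^Y\xi^pu_X\,d\xi .
\]
By \eqref{EL}, $\Psi_t=Y^pX_Y$. Thus $\Psi$ is the stream function: in the $(X,Y)$ plane its gradient is $Y^p(-u_Y,u_X)$. It solves $\operatorname{div}(Y^{-p}\nabla\Psi)=0$. So does its derivative under dilations, which is
\[
W=Y^p(Yu_X-Xu_Y)=\tfrac12Y^m(\phi_1+\phi_2)\asymp Y^mu_X .
\]
We claim that $W/\Psi\asymp m$. As $Y\to0$ this holds because $\phi_1$ is continuous and positive. On the free boundary $u_X\asymp1/r$. Along every level curve $0\le d\log r/d\log Y\le3$, since $s_1,s_2$ increase and $|X_Y|\le5$. So the claim holds at $t=\pm1$. It holds in the same way as $Y\to\infty$, where $|\nabla u|\to1$. The quotient of two positive solutions obeys the maximum principle, which proves the claim.

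The function $\vartheta=m\Psi/Y^m$ now has the required properties.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
The map $a_1$ is injective on $\cF$.
\end{proposition}

\begin{proof}
Fix $a\in\R$. By Lemma \ref{mono}, all but at most two members of $\cF$ are classical. Let $u$ and $\tilde u$ be the monotone limits of classical members whose parameters increase, respectively decrease, to $a$. By ordering, they belong to $\cF$, have parameter $a$, and enclose every member with this parameter. We prove $u=\tilde u$. Put
\[
d=\tilde X-X,\qquad q=X_t+\tilde X_t,\qquad E=|\tilde v-v|,
\]
and, integrating over $|t|<1$ and $Y>0$,
\[
\mathcal D=\iint E^2q\,Y^p,\qquad \mathcal I=\iint\frac{d^2}{qY^2}\,Y^p .
\]
As $Y\to\infty$ we have $Y\asymp r^2$, $q\asymp r$ and $X_Y,\tilde X_Y=O(r^{-1})$. Lemma \ref{diff} gives $|d|+|d_t|+Y|d_Y|=O(r^{1-\mu-\delta})$. Since $2\mu=2p-1$, the integral $\mathcal I$ is finite, and the boundary terms at infinity in the two integrations by parts below are $O(r^{-2\delta})$. Those at $Y=0$ vanish, because $d$ is bounded there and $|v|,|\tilde v|=O(Y^{-1/2})$.

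\emph{Step 1: $\mathcal D\ge cm^2\mathcal I$.} We have $d_Y=X_t\tilde X_t\det(v,\tilde v-v)$ and $|v|\le K/X_t$. Also $|d_t|=X_t\tilde X_t|1/X_t-1/\tilde X_t|$. Hence
\[
|d_Y|\le KqE,\qquad |d_t|\le q^2E .
\]
By Lemma \ref{flux}, the weight $\varrho=Y^{p-1}\min\{\vartheta,\tilde\vartheta\}\asymp Y^{p-1}/q$ satisfies $\varrho_Y\ge cm\varrho/Y$. Therefore
\[
cm\,\mathcal I\le\iint\varrho_Yd^2=-2\iint\varrho\,d\,d_Y\le K\,\mathcal I^{1/2}\mathcal D^{1/2}.
\]

\emph{Step 2: $\mathcal D\le Km\,\mathcal I$.} Subtract the equations \eqref{EL} for $u$ and $\tilde u$, multiply by $d$, and integrate. We use the algebraic identity
\[
2\Big(\frac{\tilde X_Y}{\tilde X_t}-\frac{X_Y}{X_t}\Big)d_Y-(|\tilde v|^2-|v|^2)d_t=qE^2 .
\]
We also have $r^{-2}-\tilde r^{-2}=dQ$, where $Q=4(X+\tilde X)/\big((r^2+\tilde r^2)r^2\tilde r^2\big)$. The result is
\[
\mathcal D=\int_0^\infty\big[d^2Q\big]_{t=-1}^{t=1}\,Y^p\,dY=\iint\partial_t(\omega d^2Q)\,Y^p,
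\]
for any Lipschitz $\omega$ equal to $1$ at $t=\pm1$. We take
\[
\omega=\min\{1,\ K_1r^2\vartheta^2,\ K_1\tilde r^2\tilde\vartheta^2\}.
\]
Since $r\vartheta\asymp|\nabla u|=1$ on the free boundary, this is admissible for a large absolute constant $K_1$. By Lemma \ref{flux} and $r^2,\tilde r^2\ge2Y$,
\[
\omega q^2\le\frac{Kr^2\tilde r^2}{Y},\qquad |\omega_t|\le\frac{Km\,\omega q}{Y},\qquad |Q|\le\frac2{r^2\tilde r^2},\qquad|Q_t|\le\frac{Kq}{Yr^2\tilde r^2}.
\]
Consequently
\[
|\partial_t(\omega d^2Q)|\le\frac{K|d||d_t|}{Yq^2}+\frac{Km\,d^2}{qY^2}\le\frac12qE^2+\frac{Km\,d^2}{qY^2}.
\]
We absorb the first term, working on compact intervals of $Y$ before passing to the limit. This proves Step 2.

For large $m$ the two steps force $\mathcal I=0$. Thus $u=\tilde u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Existence and uniqueness of $U_a$ follow from Theorem \ref{T4} and Proposition \ref{unique}. Uniqueness gives the continuity in $a$ and the reflection formula. We saw in the proof of Theorem \ref{T4} that $U_a\to\mp1$ locally as $a\to\pm\infty$. So each point of $\R^{2m}\times(-1,1)$ lies on some graph, and by Lemma \ref{order}(a) on only one.

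Since $U_0(0)=0$, the number $a_*=\min\{a:U_a(0)=-1\}$ is positive. For $0\le a<a_*$ the origin lies in $\Omega_{U_a}$. The linear growth of $1+U_a$ passes to the limit, so $0\in\Gamma_{-1}(U_{a_*})$. The free boundary is not a $C^1$ hypersurface there, because $O(m)\times O(m)$ preserves no hyperplane. By reflection the origin is a singular point of $\Gamma_1(U_{-a_*})$. Lemma \ref{mono} shows that there are no other singular points in the family.
\end{proof}

\end{document}
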